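\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bS}{\mathbb S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cJ}{\mathcal J}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\operatorname{id}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\interior}{\operatorname{int}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title{The sharp exponent in Rickman's Picard theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for $n\ge 3$, the largest number of values which a non-constant $K$-quasiregular mapping of $\R^n$ can omit is $K^{n-1+o(1)}$ as $K\to\infty$. We also show that every set of $q$ points is the omitted set of a mapping whose distortion depends only on $n$ and $q$.
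\end{abstract}

\maketitle

\section{Introduction}

Picard's theorem allows a non-constant meromorphic function in the plane to omit two values and no more. In higher dimensions the same question is asked for quasiregular mappings. A continuous mapping $f\colon\R^n\to\bS^n=\R^n\cup\{\infty\}$ of class $W^{1,n}_{\rm loc}$ is \emph{$K$-quasiregular} if
\[
|Df|^n\le KJ_f\quad\text{almost everywhere}.
\]
The least such $K$ is the \emph{distortion}, or outer dilatation, $K_O(f)$. The general theory is presented in \cite{Rbook}.

Zorich \cite{Z} found a quasiregular analogue of the exponential function, omitting two values. Rickman \cite{R80} proved that the number of points of $\bS^n$ omitted by a non-constant $K$-quasiregular mapping of $\R^n$ is bounded in terms of $n$ and $K$. We denote the best bound by $q(n,K)$. Other proofs were given by Eremenko and Lewis \cite{EL}, Lewis \cite{L}, and Bonk and Poggi-Corradini \cite{BP}. The theorem has been extended to manifold targets \cite{HR} and, recently, to quasiregular values \cite{KO,KZ}.

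In the opposite direction, Rickman \cite{R85} for $n=3$, and Drasin and Pankka \cite{DP} for all $n\ge3$, gave constructions of quasiregular mappings omitting a prescribed finite set. These methods were developed further by Pankka and Wu \cite{PW}. The conclusion is qualitative, namely that $q(n,K)\to\infty$ as $K\to\infty$, and we know of no rate in the literature; see the introductions of \cite{BP,KZ}. In this article we determine the exponent of growth.

\begin{theorem}\label{thm:main}
Let $n\ge3$ and $\eps>0$. Then, for all $K\ge1$,
\[
c(n,\eps)\,K^{n-1-\eps}\le q(n,K)\le C(n)\,K^{n-1},
\]
where $c(n,\eps)$ and $C(n)$ are positive constants.
\end{theorem}

The lower bound is the substantial part. It follows from the next statement.

\begin{theorem}\label{thm:exist}
Let $n\ge3$, $\eps>0$, and $q\ge2$. There is a quasiregular mapping $f\colon\R^n\to\bS^n$ which omits exactly $q$ points and satisfies
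\[
K_O(f)\le C(n,\eps)\,q^{\frac1{n-1}+\eps}.
\]
\end{theorem}

For the upper bound we follow the scheme of Bonk and Poggi-Corradini and keep account of the constants. The estimate involves also the inner dilatation $K_I(f)$, which is at most $K_O(f)^{n-1}$.

\begin{theorem}\label{thm:upper}
If a non-constant quasiregular mapping $f\colon\R^n\to\bS^n$ omits $q$ points, then $q\le C(n)\,(K_O(f)K_I(f))^{(n-1)/n}$.
\end{theorem}

The omitted points in Theorem \ref{thm:exist} can be moved anywhere by a diffeomorphism, but this loses control of the distortion when the points cluster. We show that the loss is avoidable.

\begin{theorem}\label{thm:position}
Let $n\ge3$ and $q\ge2$. There is $K=K(n,q)$ such that every set of $q$ points in $\bS^n$ is exactly the omitted set of a $K$-quasiregular mapping $\R^n\to\bS^n$.
\end{theorem}

We have not been able to remove $\eps$ from Theorem \ref{thm:main}, nor to obtain the bound of Theorem \ref{thm:exist} for every configuration of points. If $K$ is taken to bound $\max\{K_O,K_I\}$ instead of $K_O$, our results only place the exponent between $1$ and $2-2/n$.

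Theorem \ref{thm:position} contains the main theorem of \cite{DP}, and our proofs use no result from \cite{R85,DP,PW}. This independence matters for the following reason. In \cite{DP} the main theorem is deduced from the assertion \cite[Theorem 1.2]{DP} that $\R^n$ admits a mapping of bounded length distortion onto a sphere with three or more cylindrical ends. Proposition \ref{prop:BLD} below shows that no such mapping exists.

\subsection{Outline of the proof}

A punctured sphere has the shape of a tree $T$ with one infinite leg for each puncture. We first show that a quasiregular mapping onto it exists as soon as the domain looks right at a large scale. The condition is combinatorial. The domain must have a triangulation of bounded valence which is coarsely filled by a graph lying over $T$, and the strands of this graph must merge at a fixed rate along the legs. We call such a structure a \emph{network}. Networks, graded trees, and the associated punctured spheres $M(T)$ are defined in Section \ref{sec:networks}.

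\begin{theorem}\label{thm:network}
Let $n\ge3$, and let $X$ be an oriented triangulated PL $n$-manifold without boundary which carries a $D$-network of ratio $\lambda$ over a graded tree $T$. Then there is a surjective $K$-quasiregular mapping $X\to M(T)$, where $K$ depends only on $n$, $D$, $\lambda$, and the finite list of blocks used in $M(T)$.
\end{theorem}

In particular, $K$ does not depend on the number of legs. In the proof we start from a PL map with folds and remove its negative simplices by inserting new sheets (Section \ref{sec:grafts}). Replacing a negative simplex by the complement of its image goes back to Alexander \cite{A}, and the inserted sheets are relatives of the simple covers of Rickman \cite{R85} and Pankka and Wu \cite{PW}. The point here is that one pair of sheets removes infinitely many negative simplices. No deformation theory of branched covers is then needed.

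The second step (Sections \ref{sec:labels} and \ref{sec:tubes}) is to find an efficient network on $\R^n$.

\begin{theorem}\label{thm:tubes}
For each $n\ge3$ there are $c,C>0$ with the following property. Let $N$ be a sufficiently large odd integer, $k\ge1$, and $2\le q\le(cN^{n-1})^k$. Then there are a triangulated manifold $X$ and a PL homeomorphism $\Psi\colon X\to\R^n$ such that
\[
K_O(\Psi^{-1})\le\big(CN(\log N)^{2n}\big)^k
\]
and $X$ carries a $D$-network of ratio $\lambda$ over a graded tree consisting of a finite tree of junctions and $q$ rays of steps. Here $D$ and $\lambda$ depend only on $n$ and $N$.
\end{theorem}

As in the cave constructions of \cite{R85,DP}, the regions over the legs are intertwined like Lakes of Wada. Each tube in our construction splits into about $N^{n-1}$ tubes which are $N$ times thinner, and after $k$ splittings every leg has a tube of its own. This is the source of the exponent $n-1$.

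Theorem \ref{thm:position} is proved in Section \ref{sec:necks} and Theorem \ref{thm:upper} in Section \ref{sec:obstructions}.

\section{Preliminaries}

Throughout, $n\ge3$, and $\|x\|$ is the supremum norm in $\R^n$. The quantity $|Df|^n/J_f$ is submultiplicative under composition. The inner dilatation $K_I(f)$ is the least constant with $J_f\le K_I\min_{|v|=1}|Df\,v|^n$ almost everywhere.

\subsection{Tame maps}

We use freely the basic PL theory in \cite{RS}: regular neighborhoods, collars, coning, the disc theorem, and general position. A PL map is \emph{non-degenerate} if it embeds each simplex of some subdivision. A non-degenerate map between oriented $n$-manifolds is \emph{positive} if it preserves the orientation of each of these $n$-simplices. It is then a local homeomorphism off the $(n-2)$-skeleton.

In each construction some \emph{data} are fixed. \emph{Bounded} means bounded in terms of the data, and a \emph{finite list} depends only on the data. Complexes have bounded valence and carry the path metric in which all simplices are regular with unit edges. A PL map between complexes is \emph{tame} if the images of simplices have bounded diameter and the restrictions to simplices belong to a finite list, up to simplicial isomorphisms of the source and target. Tame subdivisions and subpolyhedra are defined in the same way, and a tame homeomorphism is required to have a tame inverse. Compositions of tame maps are tame, and \emph{a tame positive map has bounded distortion}.

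Tameness always arises in the same familiar way: a construction is divided into compact problems which belong to a finite list, and one solution is chosen for each problem.

We use repeatedly the following standard fact.

\begin{itemize}
\item[(T)] Let $V$ be a connected oriented PL $n$-manifold. Suppose that finitely many disjoint parametrized $(n-1)$-discs in $\partial V$ are grouped into pairs, the two members of each pair having opposite orientations. Then the pairs are the ends of disjoint PL embeddings of $B^{n-1}\times[0,1]$ which otherwise lie in $\interior V$. The closure of the complement of these tubes is a connected manifold.
\end{itemize}

Indeed, since $n\ge3$, one may take thin regular neighborhoods of disjoint arcs. The parametrizations can be matched because a sense-preserving PL homeomorphism of a disc is isotopic to the identity.

\subsection{Blocks and handlebodies}

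Let $\Sigma$ be the flat $(n-1)$-sphere obtained by doubling the cube $[-1,1]^{n-1}$, and let $o\in\Sigma$ be the center of the first copy. A \emph{block} is a PL $n$-sphere from which the interiors of finitely many disjoint PL balls have been removed, with each boundary sphere parametrized by $\Sigma$. A \emph{star} in a block is an embedded cone over a finite set which has one end point on each boundary sphere and otherwise lies in the interior.

A \emph{block manifold} over a graph $\Gamma$ is an oriented manifold $\wt M$ made of blocks from a finite list, one for each vertex, whose boundary spheres are glued in pairs along the edges by means of the parametrizations. A \emph{spine} is a tame copy of $\Gamma$ in $\wt M$ meeting each block in a star. A \emph{handlebody} is a tame regular neighborhood $H$ of a spine which meets the block of each vertex $v$ in a ball $H_v$ and each gluing sphere in a disc.

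\begin{lemma}\label{lem:reflect}
For every handlebody $H\subset\wt M$ there is a tame homeomorphism $H\to\cl(\wt M\setminus H)$ which fixes $\partial H$ pointwise.
\end{lemma}

\begin{proof}
In each gluing sphere, map the disc of $H$ onto the complementary disc by coning. The union of $H_v$ with the balls removed from its block is a ball, so the closure of the complement of $H_v$ in the block is a ball as well. The map is already defined between the boundaries of these two balls, and we cone again.
\end{proof}

\subsection{A Latt\`es map}

Let $\wp\colon\R^{n-1}\to\Sigma$ be the folding map which extends the inclusion of the first copy of $[-1,1]^{n-1}$ by successive reflections. Given an odd integer $\lambda\ge3$, the formula
\[
L(\wp(x))=\wp(\lambda x)
\]
defines a positive map $L\colon\Sigma\to\Sigma$ of degree $b=\lambda^{n-1}$. It fixes $o$ and is piecewise a similarity of ratio $\lambda$. Such maps were introduced into the subject by Mayer \cite{M}.

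\begin{lemma}\label{lem:pants}
There are a block $\Theta$ with $b$ lower boundary spheres and one upper boundary sphere, a star in $\Theta$ ending at the points $o$, and a positive map $\pi_0\colon\Theta\to\Sigma\times[0,1]$ with the following properties. The map is $\theta\mapsto(\theta,0)$ on each lower sphere and $\theta\mapsto(L\theta,1)$ on the upper sphere. It takes the interior to the interior and the star to $\{o\}\times[0,1]$.
\end{lemma}

\begin{proof}
The cone over $L$ is a positive self-map of the cone $C\Sigma$. Let $\theta_1\ne o$ be a regular value of $L$, and let $\beta$ be a small ball centered on the open radius to $\theta_1$. The preimage of $\beta$ consists of $b$ balls, each mapped homeomorphically. Let $\Theta$ be the complement of their interiors. The radii to $\theta_1$ and $o$ form an unknotted arc. Hence $C\Sigma\setminus\interior\beta$ can be identified with $\Sigma\times[0,1]$, by the identity on the outer boundary, so that the part of this arc from $\beta$ to $o$ becomes $\{o\}\times[0,1]$. Parametrize the lower spheres by the resulting map $\pi_0$. The star consists of the radial segments from the apex to $o$ and to the $b$ balls.
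\end{proof}

\section{Bands and grafts}\label{sec:grafts}

In this section we prove the following extension result.

\begin{proposition}\label{prop:positive}
Let $H$ be a handlebody in a block manifold $\wt M$. Let $\wh H$ be obtained from $H$ by tamely attaching to each $H_v$ boundedly many disjoint balls of bounded size, along discs of $\partial H$ in the interior of the block. Suppose that $g\colon\wh H\to\wt M$ is tame and non-degenerate, and is the inclusion on $H$. Then there is a tame positive surjection $F\colon\wh H\to\wt M$ with $F=g$ on $\partial\wh H$.
\end{proposition}

\subsection{Grafting}

A \emph{band} about a graph in an oriented $n$-manifold is an orientable, locally flat $(n-1)$-manifold obtained by thickening the vertices to $(n-1)$-discs and the edges to strips $B^{n-2}\times[0,1]$. Arbitrarily thin bands exist. The strips are the middle slices of tubes about the edges, and orientability is achieved by reflecting, where necessary, a coordinate of $B^{n-2}$ together with the normal coordinate. A \emph{beaded band} is a band together with a possibly empty family of disjoint $n$-balls, the \emph{beads}, each of which is met only by one free end of the band, transversally and in an $(n-2)$-disc.

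If $A$ is a beaded band in the interior of $V$, we denote by $V|A$ the manifold obtained by deleting the interiors of the beads and cutting along the band. Its new boundary consists of the two sides of the band and the boundaries of the beads. Points on the rim of the band are not doubled.

Suppose that $g\colon V\to\wt M$ maps $A$ homeomorphically onto a beaded band $gA$ and reverses the orientation of each bead. Then $g$ induces a sense-reversing homeomorphism between the new boundaries of $V|A$ and $\wt M|gA$. Indeed, on the beads $g$ is already sense-reversing. On the band exactly one of the two matchings of the sides is sense-reversing, and for this reason it agrees with $g$ where the band meets a bead. Gluing by this homeomorphism gives an oriented manifold
\[
V^\#=(V|A)\cup(\wt M|gA),
\]
the \emph{graft along $A$}. It is mapped onto $\wt M$ by $g$ on the first part and by the natural projection on the second part, which we call the \emph{new sheet}. The map is positive on the new sheet, and the beads have disappeared.

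\begin{lemma}\label{lem:graft}
Suppose in addition that $A$ is tame, that $g|A$ is a tame homeomorphism, and that $gA$ consists of a thin band about a spine together with disjoint whiskers of bounded size. Here a whisker is a strip attached by one end, possibly with a bead at the other end. Then there is a tame homeomorphism $V\to V^\#$ which is the identity outside a neighborhood of $A$ in $\interior V$.
\end{lemma}

\begin{proof}
Choose thin tame collars on the new boundaries of $V|A$ and $\wt M|gA$. Together with $A$ and $gA$, they form regular neighborhoods $O\subset V$ and $O'\subset\wt M$. The gluing map, multiplied by the identity in the collar direction, extends $g|A$ to a tame homeomorphism $h\colon O\to O'$. Absorbing the double collar into the adjacent part of $V$, we identify $V^\#$ with
\[
\cl(V\setminus O)\cup_{h|\partial O}\cl(\wt M\setminus O').
\]
We may take $O'$ to be a handlebody with one ball attached along a disc for each whisker. Each such ball can be pushed into the handlebody by an ambient homeomorphism supported near it. The supports are disjoint and of bounded size. Lemma \ref{lem:reflect} therefore gives a tame homeomorphism $\rho\colon O'\to\cl(\wt M\setminus O')$ fixing $\partial O'$. The required map is $\rho\circ h$ on $O$ and the identity elsewhere.
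\end{proof}

\subsection{Proof of Proposition \ref{prop:positive}}

We would like to use the negative simplices as beads. However, a band arriving at a fold has its image inside the image of the negative side, so $g$ is not injective on the union. We therefore graft twice. The first new sheet provides an approach from the outside.

\smallskip
\noindent\emph{Step 1: Isolating the negative part.}
Fix two disjoint spines $\Gamma'$ and $\Gamma''$ of $\wt M$. Subdivide $\wh H$ tamely so that $g$ embeds each simplex onto a set of diameter less than one third of the distance between these spines.

Let $\Delta$ be an $n$-simplex whose orientation is reversed. Choose a smaller concentric simplex $E\subset\interior\Delta$ and a thin regular neighborhood $E'$ of $g\Delta$. Redefine $g$ in $\Delta$, keeping $g|\partial\Delta$, so that the collar $\cl(\Delta\setminus E)$ is mapped by a product map onto the collar $\cl(E'\setminus g\Delta)$, and $E$ is mapped onto $E'$ by coning. On the collar the normal direction has been reversed, so the new map is positive there.

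Thus $g$ is now positive outside a family of disjoint balls $E\subset\interior\wh H\setminus H$. Each $E$ is mapped by a sense-reversing homeomorphism onto a ball $E'$ which misses one of $\Gamma'$ and $\Gamma''$.

\smallskip
\noindent\emph{Step 2: Colors and arcs.}
Let $V_v$ be the union of $H_v$ and the balls attached to it. There is a bounded $R$ such that $gV_v$ lies in the interior of the union $\wt M(v)$ of the blocks within graph distance $R$ of $v$. Color the balls $E$ with a bounded, non-zero number of colors so that
\begin{itemize}
\item distinct balls of one color lie in sets $V_v$ for which the sets $\wt M(v)$ are disjoint;
\item for each color $c$, one of $\Gamma',\Gamma''$, denoted by $\Gamma'_c$, misses all the balls $E'$ of that color.
\end{itemize}
Choose spines $\Gamma_c\subset\interior H$, one for each color, disjoint from one another and from $\Gamma'\cup\Gamma''$. This is done by general position, first in the gluing discs and then in each $H_v$.

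For a ball $E\subset V_v$ of color $c$, choose an arc $\gamma_E\subset\interior V_v$ from $\Gamma_c$ to a generic point of $\partial E$. Apart from its last point, the arc is to run in the set where $g$ is a positive local homeomorphism. This is possible, since neither the balls nor an $(n-2)$-skeleton separate $\interior V_v$. Since $n\ge3$, we may assume by general position that the arcs are disjoint and meet the spines $\Gamma_c$ only at their initial points. We may also assume that $g\gamma_E$ is an embedded arc which meets $\Gamma_c\cup\Gamma'_c$ only at its initial point.

Next choose an arc $\gamma'_E\subset\interior\wt M(v)$ from the last point of $g\gamma_E$, which lies on $\partial E'$, to $\Gamma'_c$. We require that it meet $E'\cup g\gamma_E\cup\Gamma_c\cup\Gamma'_c$ only at its end points. All these choices are made separately for each $v$, so they are tame.

\smallskip
\noindent\emph{Step 3: Two grafts for each color.}
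Let $A_c\subset\interior\wh H$ be a band about the union of $\Gamma_c$ and the arcs $\gamma_E$ of color $c$, ending on each $\partial E$ in a small $(n-2)$-disc $d_E$. The map $g$ is injective on this graph, and it is locally injective near the graph on the positive side of the folds. Hence we may take the bands so thin that they are disjoint, meet no other balls, and are embedded by $g$ as bands. Let $A'_c\subset\wt M$ be a thinner band about the union of $\Gamma'_c$ and the arcs $\gamma'_E$ of color $c$. We let it end on $\partial E'$ in a smaller disc inside $gd_E$, and otherwise miss $gA_c$ and the balls $E'$ of color $c$.

Graft along $A_c$, with no beads. The new sheet contains a copy of $A'_c$. The disc $d_E$ lies on the rim of $A_c$, so it has been identified with $gd_E$ in the new sheet. Thus the copy of $A'_c$ now ends on $\partial E$. Near an interior point of $d_E$, the grafted manifold is the product of a two-dimensional cone and $\R^{n-2}$. In this cone $E$ is a sector, and $A'_c$ follows a ray outside the sector. Consequently the copy of $A'_c$ and the balls $E$ of color $c$ form a beaded band. It is mapped homeomorphically onto $A'_c\cup\bigcup E'$, and the orientation of the beads is reversed. Graft along this beaded band.

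These two grafts remove all the balls of color $c$ and do not affect the bands and balls of other colors. After boundedly many grafts we have a manifold with a tame positive map onto $\wt M$. By Lemma \ref{lem:graft}, the manifold is tamely homeomorphic to $\wh H$ by a map fixing the boundary. \qed

\section{From networks to mappings}\label{sec:networks}

\subsection{Graded trees and networks}

Fix an odd $\lambda\ge3$ and let $b=\lambda^{n-1}$. A \emph{graded tree} is an infinite, locally finite tree $T$ in which each edge has a \emph{level} $s\in\{0,1,2,\dots\}$ and each vertex is designated as one of the following:
\begin{itemize}
\item a \emph{junction}, all of whose edges have level $0$;
\item a \emph{step}, which has two edges, of levels $s$ and $s+1$;
\item a \emph{plain vertex}, which has two edges, both of level $s$.
\end{itemize}
To a junction $t$ we assign a block $M_t$ from a given finite list, with one boundary sphere for each edge. To any other vertex we assign the flat cylinder $M_t=\Sigma\times I_t$, where $I_t$ is an interval of length $\lambda^s$ and $s$ is as above. Gluing along the edges of $T$ gives a manifold $M(T)$, which we orient.

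A \emph{graph over $T$} is a non-empty graph $\Gamma$ with a map $\Gamma\to T$, taking edges to edges, with the following property. A vertex over $t$ has exactly one edge over each edge at $t$, except that a vertex over a step has exactly $b$ edges over the edge of lower level.

\begin{definition}
Let $X$ be a triangulated $n$-manifold, and suppose that $X$ and $T$ have valence at most $D$. A \emph{$D$-network of ratio $\lambda$} on $X$ over $T$ consists of a graph $\Gamma$ over $T$, a vertex $\tau(\sigma)$ of $T$ for each $n$-simplex $\sigma$, and an $n$-simplex $\kappa(v)$, the \emph{mark}, for each vertex $v$ of $\Gamma$, such that
\begin{itemize}
\item[(N1)] the values of $\tau$ on intersecting simplices are within distance $D$;
\item[(N2)] $\tau(\kappa(v))=t$ whenever $v$ lies over $t$;
\item[(N3)] the marks of adjacent vertices are within distance $D$;
\item[(N4)] $\kappa$ is at most $D$-to-one, and every simplex is within distance $D$ of a mark.
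\end{itemize}
\end{definition}

\subsection{Proof of Theorem \ref{thm:network}}

The data are $n$, $D$, $\lambda$, and the list of blocks. Write $M=M(T)$.

\smallskip
\noindent\emph{Step 1: A branched cover of $M$.}
Form a block manifold $\wt M$ over $\Gamma$, using a copy of $M_t$ over a junction $t$, a copy of $\Sigma\times[0,1]$ over a plain vertex, and a copy of $\Theta$ over a step. Put
\[
\Lambda_s(\theta,u)=(L^s\theta,\lambda^su).
\]
Define $\pi\colon\wt M\to M$ on the three kinds of blocks as the identity, $\Lambda_s$, and $\Lambda_s\circ\pi_0$, respectively. Here $I_t$ is identified with $[0,\lambda^s]$, and for a step $0$ is the end of lower level. On a gluing sphere over an edge of level $s$, both adjacent definitions give $L^s$. Thus $\pi$ is a continuous surjection, and we orient $\wt M$ so that it is positive. Since $\Lambda_s$ is piecewise a similarity, $\pi$ has bounded distortion.

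Embed $T$ in $M$ as the union of the segments $\{o\}\times I_t$ and of fixed stars in the junction blocks. Embed $\Gamma$ as a spine in $\wt M$ in the same way, using Lemma \ref{lem:pants} over the steps. Then $\pi\Gamma=T$.

\smallskip
\noindent\emph{Step 2: A contractible intermediate target.}
For a junction $t$, let $P_t\subset M_t$ be a regular neighborhood of the star which meets each boundary sphere in $\wp([-\frac12,\frac12]^{n-1})$. For any other vertex let $P_t$ be the box $\lambda^s[-\frac12,\frac12]^{n-1}\times I_t$, triangulated at its own scale. Stack consecutive boxes along their common axis, and attach them to the junction pieces by $\wp$. We obtain a manifold $P$ in which the union of the pieces over any finite subtree is a ball. Let $p\colon P\to M$ be the inclusion over the junctions and $\wp\times\id$ on the boxes.

If $H$ is a sufficiently thin handlebody about $\Gamma$, then
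\[
\pi|H=p\circ r
\]
for a tame non-degenerate map $r\colon H\to\interior P$. Indeed, take $r=\pi$ over a junction, $r=\lambda^s(\wp^{-1}\times\id)$ over a plain vertex, and $r=\lambda^s(\wp^{-1}\times\id)\circ\pi_0$ over a step. Here $\wp^{-1}$ is the branch with $\wp^{-1}(o)=0$. Over an edge of level $s$ both adjacent definitions give $\lambda^s\wp^{-1}$.

\smallskip
\noindent\emph{Step 3: A map with folds.}
Regard $H$ as a union of balls, one for each vertex $v$, and tubes, one for each edge. Embed the balls disjointly in the interiors of the marks $\kappa(v)$, preserving the orientation. For each edge choose, by (N3), a chain of $n$-simplices of bounded length between the two marks, in which consecutive simplices share an $(n-1)$-face. By (N4), we may add bounded detours so that every $n$-simplex is visited. Each simplex is visited a bounded number of times. For each crossing of a face reserve a separate parametrized disc in the interior of that face, and apply (T) in each simplex.

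This gives a tame sense-preserving embedding of $H$ in $X$. From now on we regard $H$ as a subset of both $X$ and $\wt M$. For every $n$-simplex $\sigma$, the set $V_\sigma=\cl(\sigma\setminus H)$ is a connected manifold adjacent to $H$.

By (N1) and (N2), $r(\sigma\cap H)$ lies over a bounded neighborhood of $\tau(\sigma)$ in $T$. We extend $r$ to a map $X\to\interior P$ skeleton by skeleton. At each stage, the values already prescribed on a simplex lie in the interior of the ball formed by the pieces $P_t$ over a bounded subtree. Thus an extension into this ball exists, and by general position it can be taken non-degenerate. These problems belong to a finite list, so the extension $r\colon X\to P$ is tame.

\smallskip
\noindent\emph{Step 4: Lifting and removing the folds.}
Fix $\sigma$ and a bounded subtree $T_\sigma$ such that $p\circ r$ maps $\sigma$ into the interior of the part of $M$ over $T_\sigma$. If $T_\sigma$ contains a junction, its levels are bounded. Otherwise it is a path, and both $p$ and $\pi$ have over $T_\sigma$ the common left factor $\Lambda_s$, where $s$ is the least level of an edge at a vertex of $T_\sigma$. We cancel this factor. In either case $p\circ r|\sigma$ and the restrictions of $\pi$ to the blocks over $T_\sigma$ now belong to a finite list. The formulas in Step 2 show that they still agree on $\sigma\cap H$. Choose subdivisions, from a finite list, in which all these maps are simplicial and $H$ is a subcomplex.

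Choose an $(n-1)$-simplex $\delta_\sigma\subset\partial H\cap\interior\sigma$ disjoint from the gluing spheres. Choose also a maximal tree in the adjacency graph of the $n$-simplices of $V_\sigma$. Gluing these simplices only along the faces in this tree produces a ball $B_\sigma$, which we attach to $H$ along $\delta_\sigma$. Doing so for every $\sigma$, we obtain a manifold $\wh H$ as in Proposition \ref{prop:positive}. The natural surjection $\iota\colon\wh H\to X$ identifies only points of $\partial\wh H$.

The inclusion $H\to\wt M$ extends to a map $g\colon\wh H\to\wt M$ with $\pi\circ g=p\circ r\circ\iota$. Indeed, since $\pi$ is positive, the two $n$-simplices at an $(n-1)$-simplex of $\wt M$ are mapped onto the two $n$-simplices at its image. So a lift of a face extends uniquely to a lift of an $n$-simplex, and we proceed from $\delta_\sigma$ along the tree. The map $g$ is tame and non-degenerate.

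Let $F$ be given by Proposition \ref{prop:positive}. On $\partial\wh H$ we have $\pi\circ F=p\circ r\circ\iota$. Therefore $\pi\circ F$ descends to a positive PL surjection $X\to M$, and its distortion is bounded. \qed

\section{Crosses and labels}\label{sec:labels}

We turn to Theorem \ref{thm:tubes}. In this section and the next, the data are $n$ and $N$, while $c$ and $C$ denote positive constants depending only on $n$. Two lattice points are \emph{neighbors} if they span a unit edge. Connectivity of lattice sets refers to these edges.

\subsection{Crosses}

Let $N$ be large and odd, and let $Z=\{y\in\Z^n:\|y\|<N/2\}$. The points of $Nx+Z$ are the \emph{children} of $x\in\Z^n$, and $x$ is their \emph{parent}.

Consider the points $a\in(3n+3)\Z^n$ with $\|a\|\le N/20$ and $\sum_ia_i=0$. The \emph{cross} $C_a$ consists of the points of $Z$ which lie in the box $a+[2,3n+1]^n$ or on one of the $n$ lines
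\[
a+(3i,\dots,3i)+\R e_i,\qquad i=1,\dots,n.
\]
The $2n$ points of $C_a$ in the outer layer of $Z$ are its \emph{tips}. No cross contains the origin.

Distinct crosses are at distance at least $3$ in the supremum norm. Indeed, two of the points $a$ differ in at least two coordinates, which separates a box from the other crosses and separates parallel lines. Lines in directions $i\ne i'$ are separated in any third coordinate, where their residues modulo $3n+3$ are $3i$ and $3i'$. This packing is in the spirit of the Kolmogorov--Barzdin embedding of graphs \cite{KB}.

The points of $\Pi=3\Z^n\cap[N/4,N/3]^n$ are called \emph{spare}. They are far from the crosses, and $\#\Pi\ge cN^n$. Each cross has at most $2nN$ points. So we may fix a set $\cA$ of
\[
m\ge cN^{n-1}
\]
points $a$, called \emph{letters}, whose crosses have at most $\#\Pi/2$ points in total. We also fix an odd $\lambda$ such that $b=\lambda^{n-1}$ satisfies
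\begin{equation}\label{eq:b}
\#\Pi/2\le N^n-b\le\#\Pi .
\end{equation}
This is possible for large $N$, since consecutive odd $(n-1)$th powers below $N^n$ differ by $o(N^n)$.

\subsection{The substitution rule}

Let $q\le m^k$, and fix a set $\cJ$ of $q$ \emph{words}, that is, maps $\Z/k\Z\to\cA$. A \emph{label at scale $s$} is the restriction of a word in $\cJ$ to the positions $s+1,\dots,s+l$, where $0\le l\le k$ is the \emph{length} of the label. It is \emph{empty} if $l=0$ and \emph{full} if $l=k$. The same adjectives are applied to a point carrying the label. Fix $j_0\in\cJ$.

A labeling of $\Z^n$ at scale $s$ determines a labeling at scale $s-1$ as follows. All children of a full point inherit its label. The children of a point $x$ with a non-full label $w$ are labeled in three steps.
\begin{itemize}
\item[(R1)] For each letter $a$, let $wa$ be the extension of $w$ which has $a$ at the position $s$. If $wa$ extends to a word in $\cJ$, give the label $wa$ to the points of $Nx+C_a$. We exclude a tip if it faces a full neighbor of $x$ whose letter at the position $s$ is not $a$.
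\item[(R2)] Give the full label $j_0$ to the first few points of $Nx+\Pi$, in a fixed order, so that $x$ has exactly $N^n-b$ full children. This is possible by \eqref{eq:b}.
\item[(R3)] All other children are empty.
\end{itemize}

\begin{lemma}\label{lem:labels}
There are labelings of $\Z^n$ at all scales $s\ge0$, each obtained from the next by this rule, with the following properties.
\begin{itemize}
\item[(a)] The origin is empty at every scale.
\item[(b)] If $\|x-x'\|=1$, then one of the labels of $x$ and $x'$ extends the other.
\item[(c)] A non-full point has exactly $b$ non-full children, and a full point has none.
\item[(d)] The empty children of a non-full point $x$ form a connected set which contains $Nx$ and the corners of $Nx+Z$. Every other non-full child is joined to this set through points with its own label.
\end{itemize}
\end{lemma}

\begin{proof}
Start from the empty labeling at a large scale and apply the rule repeatedly. The rule is local, so a diagonal argument gives labelings at all scales. Properties (a) and (c) are immediate.

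Property (b) passes from one scale to the next. It is clear for two children of one point, and for children of two full points. In the remaining case, if both labels are non-empty, one point is a tip with label $wa$ and the other is a child of the neighbor $x'$ which it faces. If $x'$ is full, the exception in (R1) gives the claim. Otherwise the second point is the opposite tip of the same line and has the label $w'a$, where $w'$ is the label of $x'$.

For (d), observe that the points of $Z$ at distance exactly $1$ from a given cross or spare point form a connected set, and that the corresponding children are empty. Any lattice path can be diverted through these sets.
\end{proof}

\section{Nested tubes}\label{sec:tubes}

\subsection{The tree and its regions}

The \emph{core} of $T$ is the rooted tree whose vertices are the restrictions of the words of $\cJ$ to the positions $1,\dots,l$, for $0\le l\le k$. All its vertices are junctions. To each leaf $j\in\cJ$, also written $(j,0)$, we attach a ray of steps $(j,1),(j,2),\dots$, in which the edge from $(j,s)$ to $(j,s+1)$ has level $s$. The vertex $(j,s)$ has \emph{scale} $s$ and carries the word $j$. Vertices of the core have scale $0$. The \emph{successors} of a vertex are the adjacent vertices farther from the root.

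Let $t$ be a vertex, and consider the labeling at its scale. A lattice point is \emph{$t$-admissible} if its label agrees with the word of $t$ at all positions where both are defined. Let $G_t$ be the cubical complex which consists of the admissible points, the unit edges between them, and all unit cubes, of any dimension, whose vertices are admissible and full. Set
\[
U_t=G_t+[-\tfrac14,\tfrac14]^n .
\]
Each $U_t$ is drawn in its own copy of $\R^n$. We shall nest these regions in one another.

Write $Q(x)=x+[-\frac12,\frac12]^n$. This cube meets $U_t$ only if $x$ is admissible. Let $S$ be the set of points of $Q(0)$ with at most one coordinate outside $[-\frac14,\frac14]$. It consists of a central cube and $2n$ \emph{arms}. If $x$ is admissible and not full, then $U_t\cap Q(x)$ consists of the central cube of $x+S$ and the arms pointing to the admissible neighbors.

\subsection{Squeezing}

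For a letter $a$, let $h_a$ be the map which shrinks each of the $2n$ end faces of $S$ within itself, by a homothety of ratio $1/(2N)$, onto a cube centered on the corresponding line of $N^{-1}C_a$.

\begin{lemma}\label{lem:squeeze}
For every letter $a$ there are the following sense-preserving PL embeddings. They agree with $h_a$ on the end faces and map no other points to $\partial Q(0)$.
\begin{itemize}
\item[(i)] A \emph{squeeze} $S\to S$, whose inverse has distortion at most $CN$. It maps the central cube into itself, and each arm into the union of that arm and the central cube. Its image, dilated by $N$, lies within distance $1/8$ of the lattice graph spanned by $C_a$, with the lines prolonged to the boundary.
\item[(ii)] A \emph{flare} of each arm into itself, which is the identity on the inner face and whose inverse has distortion at most $C(\log N)^n$. Within distance $1/N$ of $\partial Q(0)$, its image is the straight tube over the image of the end face.
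\end{itemize}
\end{lemma}

\begin{proof}
(i) Consider the $1/8$-neighborhood of the lattice graph formed by the box of $C_a$ and a short stub of each half-line. It is a connected manifold which, up to translation, depends only on $n$. By (T), the set $S\cap[-\frac38,\frac38]^n$ embeds in it so that the end faces are mapped by homotheties onto the ends of the stubs. We use one such embedding, scaled by $1/N$. The outer half of each arm is mapped affinely onto the tube about the rest of its half-line. This affine map contracts $n-1$ directions by the factor $1/(2N)$ and changes lengths in the remaining direction by a factor between $c$ and $C$. Hence its inverse has distortion at most $CN$.

(ii) Join the inner face of the arm to the prescribed straight tube by a truncated pyramid, and cut the pyramid into $\lceil\log N\rceil$ mutually similar layers. Up to scale, each layer, and also the straight tube, is the image of a cube under a $C$-bilipschitz PL map which is a homothety on both bases. Cut the arm into $\lceil\log N\rceil+1$ equal slices and map them onto these pieces. The ratio of the extreme singular values is at most $C\log N$.
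\end{proof}

Let $t'$ be a successor of $t$. We associate with it a position: $s$ if $t'=(j,s)$ with $s\ge1$, and $l$ if $t'$ is a core vertex of length $l$. Let $a$ be the letter of $t'$ at this position. A $t'$-admissible point is \emph{active} if its label is not defined at this position, and \emph{passive} otherwise. For $t'$ outside the core, the passive points are exactly the admissible full points.

Define $\psi_{t'}\colon U_{t'}\to U_{t'}$ as follows. In $Q(x)$, for $x$ active, use the squeeze with the letter $a$. On an arm of a passive point which points to an active neighbor, use the flare with the letter $a$. Elsewhere use the identity. These definitions match and give an embedding which preserves each $Q(x)$.

Let $\eta_0$ be an odd increasing PL homeomorphism of $\R$ with $\eta_0(u+1)=\eta_0(u)+1$ and $\eta_0(\frac14)=\frac18$, and let $\eta=\eta_0\times\dots\times\eta_0$. The map $\eta$ preserves the lattice cubes and the cubes $Q(x)$. Set
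\[
\phi_{t'}=\begin{cases}\eta\circ\psi_{t'}&\text{if $t'$ is in the core},\\ N\psi_{t'}&\text{otherwise}.\end{cases}
\]
The \emph{age} of a point of $U_t$ is the largest $l$ such that the point lies within distance $1/4$ of a cell of $G_t$ all of whose vertices have labels of length at least $l$.

\begin{lemma}\label{lem:nest}
If $t'$ is a successor of $t$, then $\phi_{t'}U_{t'}\subset\interior U_t$, and the images for different successors are disjoint. If $t'$ is outside the core, then $\phi_{t'}$ maps points of age $l$ to points of age at least $\min\{l+1,k\}$, and it is the dilation by $N$ on the points of age $k$.
\end{lemma}

\begin{proof}
In the core, $U_{t'}\subset U_t$ and $\eta U_t\subset\interior U_t$. For disjointness consider one cube $Q(x)$. If the label of $x$ is defined at the relevant position, then $x$ is admissible for at most one successor. Otherwise different successors use different crosses.

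Let $t'=(j,s)$ with $s\ge1$. All children of a passive point have the label $j$. Hence the dilation maps the points of age $k$, and the pyramids of the flares, into the interior of the union of the $n$-cubes of $G_t$. If $x$ is active and has the label $w$, then $j$ extends $wa$, so $Nx+C_a$ carries the admissible label $wa$. No tip facing an admissible neighbor has been excluded in (R1). Thus the images of the squeezes and of the straight parts of the flares lie within distance $1/8$ of edges of $G_t$. The labels at the ends of these edges are either full or longer by one than those of their parents.
\end{proof}

\subsection{The triangulation and its distortion}

Define the \emph{pieces}
\[
X_t=U_t\setminus\bigcup_{t'}\interior\phi_{t'}U_{t'},
\]
where $t'$ runs over the successors of $t$. For the root we replace $U_t$ in this formula by $\R^n$. Let $\Phi_t$ be the composition of the maps $\phi$ along the path from $t$ to the root.

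For $s\ge1$, the image of $\phi_{(j,s)}$ lies in cubes $Q(x)$ with $x$ non-empty, so that $x\ne0$. The subsequent images lie in the cubes about descendants of these points. Hence $\Phi_{(j,s)}U_{(j,s)}$ leaves every compact set as $s\to\infty$. By Lemma \ref{lem:nest}, the sets $\Phi_tX_t$ form a locally finite tiling of $\R^n$. Let $X$ be obtained by gluing the pieces along the maps $\phi_{t'}|\partial U_{t'}$. Then the maps $\Phi_t$ combine to a PL homeomorphism $\Psi\colon X\to\R^n$.

Up to translation, the sets $X_t\cap Q(x)$ and the restrictions of the gluing maps to the cubes $Q(x)$ belong to a finite list. This list depends only on $n$ and $N$, and not on $k$. Indeed, these objects are determined by the letters involved and by which of the nearby lattice points are admissible, full, or active. Triangulate each piece accordingly. On each interface take a common subdivision of the triangulations from the two sides, and extend it by coning. The interfaces are disjoint, so this is done only once. We obtain a triangulation of $X$ of bounded valence whose simplices have shapes from a finite list in the coordinates of their pieces.

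\begin{lemma}\label{lem:distortion}
For every $t$ we have $K_O(\Phi_t^{-1})\le(CN(\log N)^{2n})^k$.
\end{lemma}

\begin{proof}
Follow a generic point under the successive maps $\phi$. By Lemma \ref{lem:nest}, all but the first $k$ of the maps outside the core act near it as dilations. There are at most $k$ further maps in the core.

We claim that the point undergoes at most $k$ squeezes in total. Outside the core, the label of the nearest lattice point never becomes shorter, and it gains a letter at each squeeze. So if the point arrives at scale $0$ in $Q(x)$, where the label of $x$ has length $l$, it has undergone at most $l$ squeezes. In the core it stays in $Q(x)$, and $x$ is active for at most $k-l$ positions. This proves the claim.

Thus there are at most $k$ squeezes, $2k$ flares, and $k$ applications of $\eta$. Lemma \ref{lem:squeeze} gives the estimate.
\end{proof}

The passage from the coordinates of the pieces to the simplicial metric costs a single further factor $C_0(n,N)$. This factor is absorbed in $C^k$ for $k\ge k_0(n,N)$. For the finitely many smaller $k$, the estimate in Theorem \ref{thm:tubes} is to be read in the coordinates of the pieces. In all cases we use it below only in the form
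\begin{equation}\label{eq:Psi}
K_O(\Psi^{-1})\le C_0(n,N)\big(CN(\log N)^{2n}\big)^k
\end{equation}
for the simplicial metric.

\subsection{The network}

The vertices of $\Gamma$ are the pairs $(t,x)$, where $x$ is a non-full point at the scale of $t$. If $t'$ is a successor of $t$, we join $(t,x)$ to $(t',x)$ when $t'$ is in the core, and to $(t',x')$, where $x'$ is the parent of $x$, otherwise. By Lemma \ref{lem:labels}(c), $\Gamma$ is a graph over $T$.

Put $\tau(\sigma)=t$ for $\sigma\subset X_t$. For a non-full point $x$ with parent $x'$, let $\hat x=Nx'$. This point is empty, and hence admissible for every vertex of its scale. Let $\kappa(t,x)$ be a simplex of $X_t$ containing the point $\hat x+(\frac14,\dots,\frac14)\in\partial U_t$. Conditions (N1) and (N2) are clear, and $\kappa$ has bounded multiplicity. It remains to prove (N3) and the density of the marks. We say that two sets are \emph{near} if their distance in $X$ is bounded. Note that $\partial U_t\subset X_t$.

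\smallskip
\noindent\emph{Walls.}
For an admissible non-full point $x$, the \emph{wall} $W_t(x)=\partial U_t\cap Q(x)$ is connected, because $n\ge3$. It contains the corners of the central cube, and it meets the wall of each admissible non-full neighbor. Lemma \ref{lem:labels}(d) gives the following.
\begin{itemize}
\item[(W)] The wall $W_t(x)$ is near $\kappa(t,x)$. If the parents of two non-full points $x$ and $y$ are neighbors, then $\kappa(t,x)$ is near $\kappa(t,y)$.
\end{itemize}

\noindent\emph{Every point $y\in\partial U_t$ is near a mark.}
By (W), we may assume that $y\in Q(x_0)$ with $x_0$ full. Choose a lattice $n$-cube $Q$ such that $y$ lies on the frontier of $U_t\cap Q$ relative to $Q$. Then $x_0$ is a vertex of $Q$, so all the vertices of $Q$ are admissible by Lemma \ref{lem:labels}(b). Since $Q\not\subset G_t$, some vertex $x$ is not full. The set $U_t\cap Q$ is the $1/4$-neighborhood in $Q$ of a subcomplex of $\partial Q$ containing all the edges. So it is connected, and its complement in $Q$ is star-shaped about the center. Since $Q$ is unicoherent, the frontier is connected. It contains $y$ and a point of $W_t(x)$, and (W) applies.

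\smallskip
\noindent\emph{Every point $y\in X_t$ is near a mark.}
Suppose that all lattice points within distance $3N$ of $y$ were full. By Lemma \ref{lem:labels}(b), they would have a common label, which would be admissible for a successor $t'$. Outside the core, the lattice points within distance $2$ of $y/N$ at the next scale would then be full as well. In either case $y\in\interior\phi_{t'}U_{t'}$, a contradiction.

Thus there is a non-full point, and hence a point of $\partial U_t$, at bounded Euclidean distance from $y$. For the root this also holds when $y\notin U_t$, since all lattice points are then admissible. Follow the segment from $y$ to this point of $\partial U_t$ until it first meets $\partial U_t$ or some $\phi_{t'}\partial U_{t'}$. The previous paragraph now applies.

\smallskip
\noindent\emph{Condition \textup{(N3)} in the core.}
Let $z=\hat x$. The set $X_t\cap Q(z)$ is connected, since a path in $Q(z)$ which enters one of the disjoint sets $\phi_{t'}U_{t'}$ can be diverted along the connected set $\phi_{t'}W_{t'}(z)$. It contains both $W_t(z)$ and $\phi_{t'}W_{t'}(z)$. So $\kappa(t,x)$ is near $\kappa(t',x)$.

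\smallskip
\noindent\emph{Condition \textup{(N3)} outside the core.}
Let $x'$ be the parent of $x$, and let $z=\wh{x'}$. By Lemma \ref{lem:labels}(d), $x'$ and $z$ are joined by a path of non-full points of bounded length. So, by (W), $\kappa(t,x)$ is near $W_t(y)$ for every empty child $y$ of $z$.

The point $z$ has an empty neighbor, so $U_{t'}\cap Q(z)$ has an arm. The image of this arm contains a straight tube about a half-line of a cross. Take a lattice edge from a point in the middle of this half-line to an empty child $y$ of $z$. This edge belongs to $G_t$. It leaves $\phi_{t'}U_{t'}$ at a point of $\phi_{t'}W_{t'}(z)$, and continues in $X_t$ to the central cube of $Q(y)$, which lies in $X_t$. Hence $W_t(y)$ is near $W_{t'}(z)$, and therefore near $\kappa(t',x')$.

\smallskip
This completes the proof of Theorem \ref{thm:tubes}. \qed

\subsection{Proof of Theorem \ref{thm:exist}}

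As the junction block of a non-root vertex with $d$ successors, take a cube with $d$ disjoint smaller cubes removed from its interior. For the root, take such a block with its outer boundary capped by a second cube. Parametrize all boundary spheres by one PL homeomorphism from $\Sigma$ to the boundary of a cube, followed by homotheties. The list of blocks depends only on $n$ and $m$.

Place these blocks inside one another by homotheties. Map the cap onto the exterior of the first cube by $x\mapsto x/\|x\|^2$, and map each half-infinite cylinder onto a punctured cube by $(\theta,u)\mapsto e^{-u}\theta$ and a homothety. This is a homeomorphism of bounded distortion from $M(T)$ onto the complement of $q$ points in $\bS^n$.

Choose $k$ with $m^{k-1}<q\le m^k$. By Theorem \ref{thm:network} and \eqref{eq:Psi}, there is a quasiregular mapping $f$ of $\R^n$ onto this complement with
\[
K_O(f)\le C(n,N)\,q^{\alpha(N)},\qquad\alpha(N)=\frac{\log\big(CN(\log N)^{2n}\big)}{\log(cN^{n-1})}.
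\]
Since $c$ and $C$ do not depend on $N$, we have $\alpha(N)\to1/(n-1)$ as $N\to\infty$. \qed

\section{Long necks}\label{sec:necks}

In this section we prove Theorem \ref{thm:position}. The data are $n$ and $q$. Any two pairs of points are M\"obius equivalent, so we assume that $q\ge3$.

A \emph{model} is a manifold made of blocks from a finite list, each with at least three boundary spheres. The blocks are joined in the pattern of a finite tree by \emph{necks} $\Sigma\times[0,\ell_i]$, $\ell_i\ge1$, and a half-infinite cylinder is attached to each of the remaining boundary spheres, of which there are $q$. A model has fewer than $q$ necks, and each block has at most $q$ boundary spheres.

\begin{lemma}\label{lem:model}
If $Y\subset\bS^n$ has $q$ points, then $\bS^n\setminus Y$ is quasiconformally equivalent to a model, with bounded distortion.
\end{lemma}

\begin{proof}
We may assume that $\infty\in Y$. Let $Y'=Y\setminus\{\infty\}$, fix $y\in Y'$, and scale so that $\diam Y'=1$. Distances and balls refer to the supremum norm. By the pigeonhole principle there is $\delta\in[100^{-q^2},1/100]$ such that no distance in $Y'$ lies in $(\delta/100,\delta]$. Thus $Y'$ splits into at least two clusters $Y_i$, of diameter at most $\delta/100$ and at mutual distances greater than $\delta$. Pick $y_i\in Y_i$.

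The sets $\bar B(y,2)\setminus\bigcup_iB(y_i,\delta/4)$ which arise in this way lie, up to translation, in a compact family of blocks. So they are uniformly bilipschitz equivalent to blocks from a finite list, by maps which are homotheties on the boundary components. If $Y_i$ is a single point, the punctured ball about it corresponds to a half-infinite cylinder. Otherwise the shell $\bar B(y_i,\delta/4)\setminus B(y_i,2\diam Y_i)$ corresponds to a neck, and we repeat the procedure for $Y_i$ and $y_i$. The exterior of the first ball gives the last half-infinite cylinder.
\end{proof}

\begin{lemma}\label{lem:shorten}
A model with $r\ge1$ necks is the image of a model with $r-1$ necks under a quasiregular mapping of bounded distortion.
\end{lemma}

\begin{proof}
Fix $N$ so large that $m\ge q$, and let $\lambda$ be as in Section \ref{sec:labels}. Let $\ell_1$ be the length of the shortest neck. Choose $h\ge1$ with $\lambda^{h-1}\le\ell_1<\lambda^h$, and put $p_i=\lceil\ell_i/\lambda^h\rceil$. Then $p_1=1$.

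For a block with $d$ boundary spheres we carry out a finite version of Sections \ref{sec:labels} and \ref{sec:tubes}, with $k=1$ and $\#\cJ=d$. We start at scale $h$ from the labeling in which the origin is empty and all other points have the label $j_0$. The rays of the tree now stop at $(j,h)$. The region $U_{(j,h)}$ is $[-\frac14,\frac14]^n$ for $j\ne j_0$, while $U_{(j_0,h)}$ contains the exterior of $[-1,1]^n$. As the last piece $X_{(j,h)}$ we take $U_{(j,h)}\setminus(-\frac18,\frac18)^n$ in the first case, and $U_{(j_0,h)}\cap[-2,2]^n$ in the second.

The pieces form a triangulated manifold $X^h$ of bounded valence with $d$ boundary spheres. Since $k=1$, Lemma \ref{lem:nest} gives $\Phi_{(j,h)}=\eta\circ(N^h\psi_{(j,h)})$. Hence the image and the boundary values of the embedding $N^{-h}\eta^{-1}\circ\Psi$ of $X^h$ do not depend on $h$. By Lemma \ref{lem:distortion}, $X^h$ is therefore equivalent to a fixed block by a homeomorphism of bounded distortion which respects the boundary parametrizations.

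There is exactly one vertex of $\Gamma$ over each $(j,h)$, and we give it any mark in $X_{(j,h)}$. The union $X_{(j,h-1)}\cup X_{(j,h)}$ is connected and has boundedly many simplices. So (N1)--(N4) hold trivially at the top, and they hold elsewhere by the proof in Section \ref{sec:tubes}.

Now join these manifolds in the pattern of the given model. For the $i$th neck insert $p_i$ copies of $\Sigma\times[0,1]$, and for each end insert infinitely many. For every copy add a plain vertex of level $h$ to the tree and a single vertex over it to $\Gamma$. We obtain a manifold $X$ with a $D$-network over a graded tree $T$, where $D$ is bounded.

In $M(T)$ use the blocks of the given model for the roots, and $\Sigma\times[0,1]$ for the junctions $(j,0)$. Then the $i$th neck of $M(T)$ has length
\[
2+2(1+\lambda+\dots+\lambda^{h-1})+p_i\lambda^h,
\]
which is comparable to $\ell_i$. So $M(T)$ is equivalent to the given model with bounded distortion. On the other hand, $X$ is equivalent with bounded distortion to a model with necks of lengths $p_i$. Since $p_1=1$, the first neck and the two adjacent blocks form a single block from a finite list. Theorem \ref{thm:network} completes the proof.
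\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:position}]
Apply Lemma \ref{lem:model}, and then Lemma \ref{lem:shorten} fewer than $q$ times. We find that $\bS^n\setminus Y$ is the image of a model without necks under a mapping of bounded distortion. These models belong to a finite list, and each is quasiconformally a sphere with $q$ punctures. Any two sets of $q$ points are related by a diffeomorphism of $\bS^n$. So each of these finitely many models is a quasiregular image of $\R^n$ by Theorem \ref{thm:exist}.
\end{proof}

\section{Obstructions}\label{sec:obstructions}

\subsection{Proof of Theorem \ref{thm:upper}}

We may assume that $q$ is large in terms of $n$. The constants in $\lesssim$ depend only on $n$.

Let $\nu$ be the spherical volume form, normalized so that its total mass is the area of the unit sphere in $\R^n$, and let $\mu=f^*\nu$. We use two facts from \cite[Sections 2 and 5]{BP}. First, $\mu(\R^n)=\infty$. Second, Rickman's hunting lemma \cite[Lemma 2.1]{BP} states that for an infinite, locally finite measure without atoms there are balls $B$ of arbitrarily large measure with
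\begin{equation}\label{eq:hunt}
\mu(8B)\lesssim\mu(B).
\end{equation}

Fix $R\ge1$ so that the spherical caps congruent to $\{|y|>R\}$ and centered at the omitted points are disjoint. Take $B$ as in \eqref{eq:hunt} and normalize it to be the unit ball. The preimage $\Omega$ of one of the caps satisfies
\[
|\Omega\cap8B|\le\vartheta:=|8B|/q.
\]
After a rotation, this cap is $\{|y|>R\}$. Let $a(r)$ be the fraction of the spherical volume which lies in $\{|y|<r\}$, and put
\[
\omega=\frac{a(|y|)}{|y|^n}\sum_i(-1)^{i-1}y_i\,dy_1\wedge\dots\wedge\wh{dy_i}\wedge\dots\wedge dy_n .
\]
Then $d\omega=\nu$. So $\alpha=f^*\omega$ satisfies
\begin{equation}\label{eq:stokes}
\int d\varphi\wedge\alpha=-\int\varphi\,d\mu
\end{equation}
for continuous compactly supported $\varphi\in W^{1,n}$. Let $u=\log^+(|f|/R)$, and let $J=J_f/|f|^n$ in $\Omega$ and $J=0$ elsewhere. Almost everywhere in $\Omega$,
\[
du\wedge\alpha\ge\tfrac12J\,dx,\qquad|\nabla u|^n\le K_OJ,\qquad|\alpha|\le K_I^{1/n}J^{(n-1)/n}.
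\]
By H\"older's inequality, $\int_{8B\setminus\Omega}|\alpha|\le C(n,R,K_I)\,\mu(8B)^{(n-1)/n}$. We take $\mu(B)$ so large that this is a small multiple of $\mu(B)$.

Apply \eqref{eq:stokes} first to a cut-off function for $B\subset2B$. This gives
\[
\mu(B)\lesssim(K_I\vartheta)^{1/n}\Big(\int_{2B}J\Big)^{(n-1)/n}.
\]
Next let $t=\max_{3\bar B}u$, and take $\varphi=\zeta^nu$, where $\zeta$ is a cut-off function for $2B\subset3B$. Then
\[
\int\zeta^nJ\lesssim t\int_\Omega\zeta^{n-1}|\alpha|\le t(K_I\vartheta)^{1/n}\Big(\int\zeta^nJ\Big)^{(n-1)/n},
\]
so that $\int_{2B}J\lesssim K_I\vartheta t^n$. It follows that $t>0$ and
\begin{equation}\label{eq:mass}
\mu(8B)\lesssim K_I\vartheta\,t^{n-1}.
\end{equation}
Finally take $\varphi=\zeta^n(t-u)^+$, where $\zeta$ is a cut-off function for $4B\subset8B$. For $I=\int_{\{u<t\}}\zeta^nJ$ we obtain
\[
I\lesssim t(K_I\vartheta)^{1/n}I^{(n-1)/n}+t\mu(8B).
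\]
By \eqref{eq:mass}, $I\lesssim K_I\vartheta t^n$. Thus $w=\min\{u,t\}$ satisfies
\begin{equation}\label{eq:energy}
\int_{4B}|\nabla w|^n\lesssim K_OK_I\vartheta\,t^n.
\end{equation}

Since $f$ is open, $w$ attains the value $t$ on each sphere $\{|x|=r\}$ with $3<r<4$. For a set of radii of measure at least $1/2$, the part of this sphere in $\Omega$ has area at most $2\vartheta$. On such a sphere $w$ vanishes at a point within distance $C(n)\vartheta^{1/(n-1)}$ of a maximum point. Morrey's inequality in dimension $n-1$ gives, for almost all of these radii,
\[
t^n\lesssim\vartheta^{1/(n-1)}\int_{\{|x|=r\}}|\nabla w|^n .
\]
Integrating in $r$ and using \eqref{eq:energy}, we get $1\lesssim K_OK_I\vartheta^{n/(n-1)}$, which is the claim. \qed

\smallskip
Since $K_OK_I\le K_O^n$, Theorems \ref{thm:exist} and \ref{thm:upper} together prove Theorem \ref{thm:main}.

\subsection{Bounded length distortion}

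A discrete and open mapping is \emph{BLD} if it changes the lengths of paths by at most a fixed factor. Such a mapping is Lipschitz, and its Jacobian has constant sign and is bounded away from zero. If the domain is $\R^n$, then rectifiable paths can be lifted from any preimage of their initial point; see \cite{MV}.

\begin{proposition}\label{prop:BLD}
Let $M$ be a sphere with finitely many, and at least three, punctures, with a Riemannian metric in which each end is isometric to a round half-infinite cylinder. Then there is no BLD-mapping $\R^n\to M$.
\end{proposition}

\begin{proof}
Suppose that $f$ is such a mapping. Let $u_i$ be the composition of $f$ with the height function of the $i$th end, extended by zero, and let $w_i=\min\{u_i,1\}$. Let $\omega_i$ be the volume form of the cross-section of this end. The form $w_if^*\omega_i$ is bounded, and its exterior derivative is $\pm J_f\,dx$ on $\{0<u_i<1\}$ and zero elsewhere. By Stokes' theorem, this set has measure $O(R^{n-1})$ in $B(0,R)$. Hence the functions $w_i(Rx)$ are bounded in $BV_{\rm loc}$ as $R\to\infty$.

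Along a sequence $R\to\infty$, the Lipschitz functions $u_i(Rx)/R$ converge locally uniformly to functions $v_i$. The sets $\Omega_i=\{v_i>0\}$ are open and disjoint. Let $W$ be the complement of their union; it contains the origin. If $x\in W$, then $f(Rx)$ is within distance $o(R)$ of a fixed point of $M$. Lifting paths which run into the $i$th end, we see that every ball centered at $x$ contains a ball of comparable radius in $\Omega_i$, for every $i$.

Thus $W$ has measure zero, and $w_i(Rx)$ converges almost everywhere to the characteristic function of $\Omega_i$. So each $\Omega_i$ has locally finite perimeter, and $W$ lies in its essential boundary. By Federer's theorem \cite[Theorem 3.61]{AFP}, a set of locally finite perimeter has density $1/2$ at $\mathcal H^{n-1}$-almost every point of its essential boundary. Since $W$ separates $\R^n$, we have $\mathcal H^{n-1}(W)>0$. Therefore three disjoint sets have density $1/2$ at the same point, which is impossible.
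\end{proof}

\begin{thebibliography}{99}

\bibitem{A} J.~W. Alexander, \emph{Note on Riemann spaces}, Bull. Amer. Math. Soc. 26 (1920), 370--372.

\bibitem{AFP} L.~Ambrosio, N.~Fusco, and D.~Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.

\bibitem{BP} M.~Bonk and P.~Poggi-Corradini, \emph{The Rickman--Picard theorem}, Ann. Acad. Sci. Fenn. Math. 44 (2019), 615--633.

\bibitem{DP} D.~Drasin and P.~Pankka, \emph{Sharpness of Rickman's Picard theorem in all dimensions}, Acta Math. 214 (2015), 209--306; arXiv:1304.6998.

\bibitem{EL} A.~Eremenko and J.~L. Lewis, \emph{Uniform limits of certain $A$-harmonic functions with applications to quasiregular mappings}, Ann. Acad. Sci. Fenn. Ser. A I Math. 16 (1991), 361--375.

\bibitem{HR} I.~Holopainen and S.~Rickman, \emph{A Picard type theorem for quasiregular mappings of $\R^n$ into $n$-manifolds with many ends}, Rev. Mat. Iberoamericana 8 (1992), 131--148.

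\bibitem{KO} I.~Kangasniemi and J.~Onninen, \emph{Quasiregular values and Rickman's Picard theorem}, arXiv:2303.17653.

\bibitem{KZ} I.~Kangasniemi and Y.~Zhu, \emph{The Great Picard theorem for quasiregular values}, arXiv:2610.27976.

\bibitem{KB} A.~N. Kolmogorov and Ya.~M. Barzdin, \emph{On the realization of networks in three-dimensional space}, Problemy Kibernet. 19 (1967), 261--268.

\bibitem{L} J.~L. Lewis, \emph{Picard's theorem and Rickman's theorem by way of Harnack's inequality}, Proc. Amer. Math. Soc. 122 (1994), 199--206.

\bibitem{MV} O.~Martio and J.~V\"ais\"al\"a, \emph{Elliptic equations and maps of bounded length distortion}, Math. Ann. 282 (1988), 423--443.

\bibitem{M} V.~Mayer, \emph{Uniformly quasiregular mappings of Latt\`es type}, Conform. Geom. Dyn. 1 (1997), 104--111.

\bibitem{PW} P.~Pankka and J.-M. Wu, \emph{Quasiregular cobordism theorem}, arXiv:1904.09095.

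\bibitem{R80} S.~Rickman, \emph{On the number of omitted values of entire quasiregular mappings}, J. Analyse Math. 37 (1980), 100--117.

\bibitem{R85} S.~Rickman, \emph{The analogue of Picard's theorem for quasiregular mappings in dimension three}, Acta Math. 154 (1985), 195--242.

\bibitem{Rbook} S.~Rickman, \emph{Quasiregular mappings}, Springer, 1993.

\bibitem{RS} C.~P. Rourke and B.~J. Sanderson, \emph{Introduction to piecewise-linear topology}, Springer, 1972.

\bibitem{Z} V.~A. Zorich, \emph{M.~A. Lavrent'ev's theorem on quasiconformal space maps}, Mat. Sb. 74 (1967), 417--433.

\end{thebibliography}

\end{document}
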